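\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb,geometry,enumerate,esint}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}

\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\RCD}{RCD}
\DeclareMathOperator{\sing}{sing}
\newcommand{\R}{\mathbb R}
\newcommand{\m}{\mathfrak m}
\newcommand{\Ha}{\mathcal H}

\begin{document}
\title[Harmonic maps under a lower Ricci bound]{Regularity and Convergence of Harmonic Maps under a Lower Ricci Curvature Bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove partial regularity and compactness for energy minimizing maps from $\RCD(K,n)$ spaces into closed simply connected Riemannian manifolds. The estimates are uniform under collapsing, and on non-collapsed spaces the singular set has the optimal dimension bound $n-3$. We also obtain a convergence theorem for other closed targets, and show that it fails for smooth harmonic maps which are not minimizing.
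\end{abstract}
\maketitle

Schoen and Uhlenbeck \cite{SU} proved that an energy minimizing map from an $n$-manifold into a closed manifold is smooth outside a closed set of dimension at most $n-3$. Luckhaus \cite{Lu} proved that limits of such maps are again minimizing. The constants in this theory depend on the local geometry of the domain, through coordinates and through the monotonicity formula. Sinaei \cite{Si} asked when harmonic maps on a degenerating sequence of manifolds converge to a harmonic map on the limit space. She showed that they do, along a subsequence, if the diameters are bounded, the sectional curvatures are bounded on both sides, and the energy densities are bounded in $L^\infty$.

For harmonic functions, the work of Cheeger and Colding \cite{CC} shows that a lower bound on the Ricci curvature is enough. The natural domains are then the $\RCD(K,n)$ spaces, which include the $n$-manifolds with $\Ric\geq K$ and their measured Gromov-Hausdorff limits. On these spaces, Gigli \cite{Gi} and Mondino-Semola \cite{MS} proved Lipschitz regularity of harmonic maps into $\mathrm{CAT}(0)$ spaces, and Gennaioli \cite{Ge} treated small balls in $\mathrm{CAT}(\kappa)$ spaces. These hypotheses exclude singularities. Convergence of energy functionals is studied in \cite{KS,HS}.

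For general closed targets, partial regularity is known for bounded measurable metrics (Shi \cite{Shi}; see Cheng \cite{Ch} for compactness) and for Alexandrov spaces (Lin \cite{Li}, Ge-Jiang-Zhang \cite{GJZ}). These results use bi-Lipschitz charts. The recent preprint \cite{OAI} constructs such charts around the regular points of a non-collapsed $\RCD$ space, and with \cite{Shi} this gives partial H\"older continuity near those points. It does not reach the rest of the space. Nor does it apply to collapsed limits, which may have no manifold points at all \cite{HNW}.

Our main result is a Schoen-Uhlenbeck theorem on arbitrary $\RCD(K,n)$ spaces, with no assumption on the curvature of the target or on the size of the image. Throughout, $2\leq n<\infty$ and $N$ is a closed connected Riemannian manifold. We write
\[
\theta_u(x,r)=r^2\fint_{B_r(x)}|du|^2\,d\m ,
\]
and $\sing u$ is the complement of the largest open set on which $u$ is locally Lipschitz.

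\begin{thm}\label{reg}
Let $N$ be simply connected. There are $\epsilon>0$, $p>2$ and $C$, depending only on $n$ and $N$, such that the following hold for every $\RCD(-1,n)$ space $(X,d,\m)$ and every energy minimizing map $u:B_4(o)\to N$.
\begin{enumerate}[i.]
\item If $B_r(x)\subset B_4(o)$, $r\leq1$ and $\theta_u(x,r)\leq\epsilon$, then $u$ is locally Lipschitz on $B_{r/2}(x)$, and $r^2|du|^2\leq C\theta_u(x,r)$ there.
\item For $0<r<1$,
\begin{equation}\label{Lp}
\fint_{B_1(o)}|du|^p\,d\m\leq C,\qquad
\frac{\m\big(\{x\in B_1(o):\dist(x,\sing u)<r\}\big)}{\m(B_1(o))}\leq Cr^p .
\end{equation}
\item If $X$ is non-collapsed, that is $\m=\Ha^n$, then $\dim_{\Ha}\sing u\leq n-3$. Moreover \eqref{Lp} holds for every $p\in(2,3)$, with $C$ depending also on $p$ and on a lower bound for $\Ha^n(B_1(o))$.
\item In general, $\dim_{\Ha}(\sing u\cap\mathcal R_k)\leq k-3$, where $\mathcal R_k$ is the set of points at which every measured tangent space is $\R^k$.
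\end{enumerate}
\end{thm}

A set of negative dimension is understood to be empty. The map $(x,y)\mapsto x/|x|$ from $\R^3\times\R^{n-3}$ to $S^2$ shows that the dimension bound and the range of exponents in iii are optimal. The next theorem answers Sinaei's question for minimizers. It allows collapsing and assumes no bound on the energy.

\begin{thm}\label{comp}
Let $N$ be simply connected. Let $(X_i,d_i,\m_i,o_i)$ be $\RCD(K,n)$ spaces converging to $(X,d,\m,o)$ in the pointed measured Gromov-Hausdorff sense, and let $u_i:B_R(o_i)\to N$ be energy minimizing. Then a subsequence converges strongly in $W^{1,2}_{loc}$ to an energy minimizing map $u:B_R(o)\to N$. Near each point outside $\sing u$, the maps $u_i$ are eventually uniformly Lipschitz and converge uniformly.
\end{thm}

When $N$ is not simply connected, comparison maps are harder to construct. We build them from random triangles and obtain the following.

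\begin{thm}\label{gen}
Let $(M_i,o_i)$ be complete Riemannian $n$-manifolds with $\Ric\geq-1$ which, with the measures $\m_i=\vol/\vol B_1(o_i)$, converge to $(X,d,\m,o)$. Let $u_i:B_1(o_i)\to N$ be energy minimizing, with $\sup_i\theta_{u_i}(o_i,1)<\infty$. Assume one of the following.
\begin{enumerate}[I.]
\item $\inf_i\vol B_1(o_i)>0$, and $N$ is arbitrary.
\item The Dehn function of $\pi_1(N)$ is at most quadratic.
\end{enumerate}
Then a subsequence converges in $L^2_{loc}$ to a weakly harmonic map $u:B_1(o)\to N$. Outside a relatively closed set of $\sigma$-finite codimension two measure, $u$ is locally Lipschitz and the convergence is locally uniform.
\end{thm}

Condition II holds if $\pi_1(N)$ is finite or abelian, or if $N$ has nonnegative Ricci curvature or nonpositive sectional curvature. Minimality cannot be replaced by smoothness in any of these theorems.

\begin{thm}\label{ex}
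There are a metric $h$ on $S^3$, metrics $g_i$ on $S^2\times S^2$ with $\Ric\geq-1$ and bounded diameter, and smooth harmonic maps $u_i:(S^2\times S^2,g_i)\to(S^3,h)$ with $\sup_i\fint|du_i|^2<\infty$, such that $u_i$ converges in $L^2$ to a map on the limit space which is not weakly harmonic. No constants $\epsilon,C$ make Theorem \ref{reg}.i true for all these maps.
\end{thm}

We do not know whether Theorem \ref{reg}.i holds for every closed target, or whether \eqref{Lp} holds for all $p<3$ on collapsed spaces.

Section 1 collects the known results that we use. Section 2 contains the proofs of Theorems \ref{reg} and \ref{comp}. No monotonicity formula is available on $X$, and we use one only on flat cones, after several blow-ups. In Section 3 we prove Theorem \ref{gen}, treating the two cases in turn. The example of Theorem \ref{ex} is constructed in the Appendix.

\section{Background}

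Unless stated otherwise, $X$ is an $\RCD(-1,n)$ space, $\m$ has full support, $B_r=B_r(o)$, and constants $c,C>0$ depend only on $n$ and $N$. The mean of $u$ over $B$ is $u_B$. The codimension two measure is the Hausdorff-type measure obtained by giving $B_r(x)$ the weight $r^{-2}\m(B_r(x))$.

\subsection{Harmonic maps}
Embed $N$ isometrically in a closed ball $\mathbb B\subset\R^q$ centered at $0$. Let $\pi$ be the nearest point projection, defined on a small closed tubular neighborhood of $N$. The space $W^{1,2}(\Omega,N)$ consists of the maps in $W^{1,2}(\Omega,\R^q)$ with values in $N$ almost everywhere. A map $u\in W^{1,2}_{loc}(\Omega,N)$ is \emph{energy minimizing} if $\int_E|du|^2\leq\int_E|dw|^2$ whenever $w\in W^{1,2}_{loc}(\Omega,N)$ agrees with $u$ outside a compact set $E\subset\Omega$. The variations $\pi(u+t\eta)$ show that $u$ is then \emph{weakly harmonic}:
\begin{equation}\label{EL}
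\int\langle du,d\eta\rangle+\langle du,D^2\pi(u)(du,\eta)\rangle\,d\m=0
\end{equation}
for all bounded $\eta\in W^{1,2}(\Omega,\R^q)$ with compact support. In particular $|\Delta u|\leq C|du|^2$.

\begin{lemma}[Hardt-Lin \cite{HL}, \S6]\label{HL}
If $N$ is simply connected, there is a map $\mathcal P\in W^{1,2}(2\mathbb B,N)$ which agrees with $\pi$ near $N$.
\end{lemma}

We will compose with singular maps by the usual averaging device.

\begin{lemma}\label{avg}
Let $D,T\subset\R^k$ and $U\subset X$ be bounded open sets. Let $G\in W^{1,2}(D,\R^q)$ and $\phi\in W^{1,2}(U,\R^k)$, with $\phi(U)-T\Subset D$. For almost every $t\in T$, the map $G(\phi-t)$ is in $W^{1,2}(U)$ and $|d(G(\phi-t))|\leq|DG|(\phi-t)\,|d\phi|$.
\end{lemma}

\begin{proof}
Let $G_j$ be mollifications of $G$. By Fubini's theorem,
\[
\int_T\int_U|G_j-G|^2(\phi-t)+|DG_j-DG|^2(\phi-t)\,|d\phi|^2\,d\m\,dt\longrightarrow0 .
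\]
Along a subsequence, the chain rule for $G_j$ passes to the limit for almost every $t$.
\end{proof}

\subsection{Estimates on $\RCD$ spaces}
The space $X$ is proper and geodesic, and satisfies the Bishop-Gromov inequality. Hence $\m$ is doubling on bounded scales and metric spheres are null sets. For some $p_0(n)>2$ and all $r\leq1$ we have \cite{Ra,HK}
\begin{equation}\label{poinc}
\Big(\fint_{B_r(x)}|u-u_{B_r(x)}|^{p_0}\Big)^{2/p_0}\leq C\theta_u(x,r).
\end{equation}
A function with $|df|\leq\Lambda$ on $B_{2r}(x)$ is $\Lambda$-Lipschitz on $B_r(x)$. There are cut-off functions with controlled gradient and Laplacian \cite[Lemma 3.1]{MN}. For $0<t\leq1$, the kernel of the heat semigroup $P_t$ satisfies \cite{JLZ}
\begin{equation}\label{heat}
p_t(x,y)+\sqrt t\,|d_xp_t(x,y)|\leq\frac{C}{\m(B_{\sqrt t}(x))}\,e^{-d(x,y)^2/5t}.
\end{equation}

\subsection{Convergence}
A convergent sequence $X_i\to X$ is realized in a proper metric space $Z$, with $o_i\to o$ and $\m_i\rightharpoonup\m$. Let $u_i$ be uniformly bounded maps on $B_R(o_i)$. We say that $u_i\to u$ in $L^2_{loc}$ if $u_i\m_i\rightharpoonup u\m$ and $|u_i|^2\m_i\rightharpoonup|u|^2\m$ in the open ball of $Z$ with center $o$ and radius $R$. The convergence is \emph{strong in} $W^{1,2}_{loc}$ if also $|du_i|^2\m_i\rightharpoonup|du|^2\m$ there. Both notions are preserved by linear combinations.

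\begin{thm}[\cite{GMS,AH1,AH2}]\label{stab}
Let $X_i\to X$ be $\RCD(K,n)$ spaces.
\begin{enumerate}[i.]
\item If $u_i$ are uniformly bounded and have locally bounded energy, a subsequence converges in $L^2_{loc}$ to some $u\in W^{1,2}_{loc}$. Every weak limit of $|du_i|^2\m_i$ dominates $|du|^2\m$.
\item If also $\Delta u_i$ is uniformly bounded, the convergence is strong in $W^{1,2}_{loc}$, and $\Delta u_i\,\m_i\rightharpoonup\Delta u\,\m$.
\item Every compactly supported Lipschitz map $v:X\to\mathbb B$ is a limit, locally uniformly and strongly in $W^{1,2}_{loc}$, of uniformly Lipschitz maps $v_i:X_i\to\mathbb B$.
\end{enumerate}
\end{thm}

In iii one extends $v$ to $Z$ and applies the heat flow of $X_i$ for a time that tends to zero slowly.

\subsection{Non-collapsed spaces}\label{nc}
Suppose $\m=\Ha^n$. Then $n$ is an integer, and $\Ha^n(B_r(x))\leq Cr^n$ for $r\leq1$. A limit of such spaces with $\Ha^n(B_1(o_i))\geq v>0$ is again non-collapsed, and the measures converge. Every tangent space is a non-collapsed $\RCD(0,n)$ metric cone. The density $\Theta(x)=\lim_{r\to0}\Ha^n(B_r(x))/\omega_nr^n$ is lower semicontinuous. For these facts see \cite{CC,DG}.

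By the splitting theorem \cite{Gi2}, a tangent cone of $\R^m\times C'$, where $C'$ is a cone, has the form $\R^{m+1}\times C''$ at every point off the \emph{spine} $\R^m\times\{\text{vertex}\}$. A non-collapsed $\RCD(0,2)$ cone is a cone over a circle or an interval \cite{Ke,KL}. If $X$ is a non-collapsed limit of manifolds, then $\{\Theta<1\}$ has $\sigma$-finite $\Ha^{n-2}$-measure \cite{CC,CJN}.

We also need the transformation theorem and the canonical Reifenberg theorem of Cheeger-Jiang-Naber \cite[\S7]{CJN}. Their extensions to $\RCD$ spaces are in \cite[\S3]{BNS} and \cite{HP}. We use the following form.

\begin{thm}\label{chart}
There is $\delta=\delta(n)\in(0,1)$ with the following property. Let $X$ be a non-collapsed $\RCD(-\delta,n)$ space with $\Ha^n(B_{100})\geq(1-\delta)\omega_n100^n$. Then there is a homeomorphism $h$ from $B_2$ onto an open subset of $\R^n$ such that, for all $x\in B_1$ and $r\leq1$, some invertible affine map $T=T_{x,r}$ satisfies $Th(x)=0$ and
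\[
|Th(y)-Th(z)|\leq Cd(y,z),\qquad\big||Th(y)-Th(z)|-d(y,z)\big|\leq10^{-4}r
\]
for all $y,z\in B_r(x)$.
\end{thm}

If $d(x,y)+s<r$, then
\begin{equation}\label{onto}
Th(B_s(y))\supset\{\xi\in\R^n:|\xi-Th(y)|<s-10^{-4}r\},
\end{equation}
because the left side meets this Euclidean ball in a relatively open and closed set containing its center.

\section{Proof of the Regularity and Convergence Theorems}

\subsection{Comparison maps}
In this subsection $N$ is simply connected. We use the projection method of Hardt, Kinderlehrer and Lin \cite{HKL,HL}, which needs no coordinates on the domain.

\begin{lemma}\label{proj}
For each $\eta\in(0,1]$ there are $\sigma,C_\eta>0$ as follows. For every bounded open set $U$ and $v\in W^{1,2}(U,\mathbb B)$ there is $w\in W^{1,2}(U,N)$ with $|w-v|\leq C_\eta\dist(v,N)$ such that, for $E=\{\dist(v,N)\geq\sigma\}$,
\[
|dw|^2\leq(1+\eta)|dv|^2\ \text{ on }U\setminus E,\qquad\int_E|dw|^2\leq C_\eta\int_E|dv|^2 .
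\]
\end{lemma}

\begin{proof}
For small $\sigma$ and $|t|<\sigma$, the map $\pi_t=\pi(\cdot-t)|_N$ is a diffeomorphism of $N$ which is $C^1$-close to the identity. Put $w_t=\pi_t^{-1}(\mathcal P(v-t))$. By Lemma \ref{avg} this is a Sobolev map for almost every $t$. It satisfies both pointwise bounds if $\sigma$ is small. The mean of $\int_E|dw_t|^2$ over $|t|<\sigma$ is at most $C\sigma^{-q}\|D\mathcal P\|_{L^2}^2\int_E|dv|^2$.
\end{proof}

Let $A=\{s<d(o,\cdot)<s+\ell\}$ be a shell in a ball on which $u$ and $w$ are $W^{1,2}$ maps into $N$. Interpolate linearly between $w$ and $u$ across $A$, and apply the lemma with $\eta=1$. We get a $W^{1,2}$ map $z$ into $N$, equal to $w$ on $\{d(o,\cdot)\leq s\}$ and to $u$ outside $B_{s+\ell}$, with
\begin{equation}\label{glue}
\int_A|dz|^2\leq C\int_A|du|^2+|dw|^2+\ell^{-2}|u-w|^2 .
\end{equation}
Suppose $u$ is minimizing on $B_R$, and put $\Phi(s)=\int_{B_s}|du|^2$. Taking $w$ constant gives
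\[
\Phi(s)\leq\tfrac{C}{C+1}\Phi(s+\ell)+C\ell^{-2}\m(B_R).
\]
Iterating over shells whose widths decrease slowly and geometrically, we obtain, as in \cite{HKL},
\begin{equation}\label{univ}
\int_{B_s}|du|^2\leq C(R-s)^{-2}\m(B_R),\qquad0<s<R.
\end{equation}
The constants in \eqref{glue} and \eqref{univ} depend only on $N$.

\begin{lemma}\label{rec}
Let $X_i\to X$, $w\in W^{1,2}_{loc}(B_R,N)$ and $s<R$. There are $w_i\in W^{1,2}(B_s(o_i),N)$ converging to $w$ strongly in $W^{1,2}_{loc}$.
\end{lemma}

\begin{proof}
Approximate $w$ in $W^{1,2}(B_s)$ by a compactly supported Lipschitz map $v:X\to\mathbb B$. Take $v_i$ from Theorem \ref{stab}.iii and apply Lemma \ref{proj} on $B_s(o_i)$. The resulting maps satisfy
\begin{align*}
\limsup_i\int|dw_i|^2\,d\m_i&\leq(1+\eta)\int_{B_s}|dv|^2+C_\eta\int_{B_s\cap\{|v-w|\geq\sigma/2\}}|dv|^2,\\
\limsup_i\int|w_i-v_i|^2\,d\m_i&\leq C_\eta^2\int_{B_s}|v-w|^2 .
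\end{align*}
Let $v\to w$ and then $\eta\to0$. A diagonal sequence converges to $w$ in $L^2_{loc}$ and satisfies $\limsup\int|dw_i|^2\,d\m_i\leq\int_{B_s}|dw|^2$. By Theorem \ref{stab}.i the convergence is strong.
\end{proof}

\subsection{Small energy}
Here $N$ is arbitrary. We isolate the comparison property that is needed.

\begin{defin}\label{cut}
A map $u\in W^{1,2}(B_1,N)$ \emph{can be cut} in $B_1$ if the following holds, with constants $C$ and $c(\ell)>0$ that otherwise depend only on $n,N$. Let $0<s<s+\ell<1$ and $A=\{s<d(o,\cdot)<s+\ell\}$. Let $w:B_1\to N$ be $\Lambda$-Lipschitz, with
\[
\theta_u(o,1)+\Lambda^2+\fint_{B_1}|u-w|^2\leq c(\ell).
\]
Then there is $z\in W^{1,2}(B_1,N)$, equal to $w$ on $\{d(o,\cdot)\leq s\}$ and to $u$ outside $B_{s+\ell}$, with
\begin{equation}\label{cuteq}
\int_A|dz|^2\leq C\int_A|du|^2+\Lambda^2+\ell^{-2}|u-w|^2 .
\end{equation}
For smaller balls the notion is defined by rescaling.
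\end{defin}

By \eqref{glue}, every map into a simply connected $N$ can be cut. So Theorem \ref{reg}.i follows from the next proposition. The use of the heat kernel to pass from a Morrey bound to a Lipschitz bound follows \cite{GJZ}.

\begin{prop}\label{eps}
Let $u$ be minimizing on $B_1$, and suppose that it can be cut in every ball $B_r(x)\subset B_1$ with $r\leq1$. If $\theta=\theta_u(o,1)\leq\epsilon(n,N)$, then $|du|^2\leq C\theta$ on $B_{1/2}$.
\end{prop}

\begin{proof}
Normalize $\m(B_1)=1$. Choose $\chi$ equal to $1$ on $B_{1/3}$, supported in $B_{2/3}$, with $|\chi|+|d\chi|+|\Delta\chi|\leq C$. The map $f=\chi(u-u_{B_1})$ satisfies $\Delta f=g_1+g_2$, where
\[
g_1=\chi\Delta u,\qquad g_2=2\langle d\chi,du\rangle+(u-u_{B_1})\Delta\chi .
\]
We have $\|g_1\|_{L^1}\leq C\theta$ and $\|f\|_{L^1}+\|g_2\|_{L^1}\leq C\sqrt\theta$, and $g_2=0$ on $B_{1/3}$. Test the equation with $P_t\phi$, for $\phi\in L^2\cap L^\infty$, and integrate in $t$. This gives $u=H+J$ on $B_{1/3}$, with
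\[
H=u_{B_1}+P_1f-\int_0^1P_tg_2\,dt,\qquad J=-\int_0^1P_tg_1\,dt .
\]
By \eqref{heat}, $|P_tg_2|+|dP_tg_2|\leq Ct^{-(n+1)/2}e^{-c/t}\sqrt\theta$ on $B_{1/4}$. Hence
\[
|H-u_{B_1}|+\Lip H\leq C\sqrt\theta\quad\text{on }B_{1/8}.
\]
By \eqref{poinc}, $\|J\|_{L^{p_0}(B_{1/8})}\leq C\sqrt\theta$. Also $\|J\|_{L^1}\leq C\theta$. Interpolation gives $\int_{B_{1/8}}|J|^2\leq C\theta^{1+\gamma}$ with $\gamma=\gamma(n)>0$.

Since $\dist(u_{B_1},N)\leq C\sqrt\theta$, the map $w=\pi(H)$ is defined on $B_{1/8}$ for small $\theta$. It is $C\sqrt\theta$-Lipschitz, and $|u-w|\leq2|J|$. Let $\tau<1/16$ and divide $B_{2\tau}\setminus B_\tau$ into $k$ shells of equal width. On one of them $u$ has energy at most $\theta/k$. If $\theta$ is small in terms of $\tau$ and $k$, we can cut $u$ along that shell. Minimality gives
\[
\int_{B_\tau}|du|^2\leq C\theta\,\m(B_{2\tau})+C\theta/k+C(k/\tau)^2\theta^{1+\gamma}.
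\]
Recall that $\m(B_\tau)\geq c\tau^n$. Choosing $k$ large and then $\theta$ small, we get $\theta_u(o,\tau)\leq C_1\tau^2\theta$, with $C_1$ independent of $\tau$. Fix $\tau$ so that $C_1\tau^2\leq\tau^{3/2}$.

This decay can be iterated, starting from $B_{1/2}(x)$ for any $x\in B_{1/4}$. After decreasing $\epsilon$ we obtain
\[
\fint_{B_r(x)}|g_1|\leq C\theta r^{-1/2},\qquad x\in B_{1/4},\quad0<r\leq2 .
\]
Summing \eqref{heat} over dyadic annuli now gives $|dP_tg_1|\leq C\theta t^{-3/4}$ on $B_{1/4}$. Thus $J$ is $C\theta$-Lipschitz on $B_{1/8}$, and $u$ is $C\sqrt\theta$-Lipschitz there. Apply this conclusion to the balls $B_{1/2}(x)$ with $x\in B_{1/2}$.
\end{proof}

\subsection{Compactness}

\begin{proof}[Proof of Theorem \ref{comp}]
By \eqref{univ} and Theorem \ref{stab}.i, we may assume that $u_i\to u$ in $L^2_{loc}$ and $|du_i|^2\m_i\rightharpoonup\mu\geq|du|^2\m$. The limit $u$ has values in $N$. Let $w\in W^{1,2}_{loc}(B_R,N)$ agree with $u$ outside $B_{s_0}$, and fix $s_0<s_1<R$. Lemma \ref{rec} gives $w_i\to w$ on $B_{s_1}(o_i)$.

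Put $\nu=\mu+|dw|^2\m$ and choose $s\in(s_0,s_1)$ with $\nu(\{d(o,\cdot)=s\})=0$. On the shell with radii $s$ and $s+\ell<s_1$, the integral of $|u_i-w_i|^2$ tends to zero. So \eqref{glue} and the minimality of $u_i$ give
\[
\mu(B_s)\leq\int_{B_s}|dw|^2+C\nu(\{s\leq d(o,\cdot)\leq s+\ell\}).
\]
Letting $\ell\to0$, we find $\int_{B_s}|du|^2\leq\mu(B_s)\leq\int_{B_s}|dw|^2$. Hence $u$ is minimizing, and the choice $w=u$ shows that $\mu=|du|^2\m$.

If $x\notin\sing u$, then $\theta_u(x,r)<\epsilon$ for some small $r$. By strong convergence, $\theta_{u_i}(x_i,r)<\epsilon$ for $x_i\to x$ and large $i$. Theorem \ref{reg}.i gives a uniform Lipschitz bound near $x_i$, and uniform convergence follows.
\end{proof}

\subsection{The singular set}
Again $N$ is simply connected. We first adapt Federer's dimension reduction. The additional step is to move the singular set onto the spine of a flat cone.

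\begin{prop}\label{dim}
The dimension bounds in Theorem \ref{reg}.iii and iv hold.
\end{prop}

\begin{proof}
Let $s\geq0$ and $E\subset\sing u$ with $\Ha^s(E)>0$. At $\Ha^s$-almost every $x\in E$ there are $r_j\to0$ with $\Ha^s_\infty(E\cap B_{r_j}(x))\geq c(s)r_j^s$. By Theorem \ref{comp}, the rescaled maps subconverge to a minimizing map $u'$ on a tangent space at $x$, and limits of singular points are singular. The content $\Ha^s_\infty$ is upper semicontinuous under Hausdorff convergence of compact sets. Hence $\Ha^s(\sing u')>0$. We call this \emph{blowing up along $E$}. Taking $E=\sing u\cap\mathcal R_k$ and applying \cite{SU} on $\R^k$ proves iv.

Now let $X$ be non-collapsed. Take $s\in(n-3,n-2]$ with $s\geq0$, and suppose $\Ha^s(\sing u)>0$. After blowing up we may assume that $X=\R^m\times C'$ is a cone. If the part of $\sing u$ off the spine has positive $\Ha^s$-measure, we blow up along it, and $m$ increases. After finitely many steps,
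\begin{equation}\label{spine}
\Ha^s(\sing u\cap\text{spine})>0 .
\end{equation}
Then $m\geq s$, so $m\geq n-2$. Therefore $C'$ has dimension at most two, and $X$ is a flat manifold outside a closed null set.

The radial deformations $x\mapsto(1+t\xi(|x|))x$ about a point of the spine are bi-Lipschitz homeomorphisms of $X$, for $\xi$ smooth with compact support and $t$ small. The classical first variation, computed on the flat part, gives
\[
R^{2-n}\int_{B_R}|du|^2-r^{2-n}\int_{B_r}|du|^2=2\int_{B_R\setminus B_r}|x|^{2-n}|\partial_{|x|}u|^2
\]
for balls centered on the spine. By strong convergence, every blow-up at a point of the spine is a minimizing map on the same cone which is homogeneous of degree zero. Blowing up along a subset of the spine preserves \eqref{spine}. So we may assume that $u$ is homogeneous.

Let $V\subset\R^m$ be the subspace of translations that leave $u$ invariant. If $\dim V<s$, we blow up along $(\sing u\cap\text{spine})\setminus V$, at a point $x$. The new map is homogeneous and invariant under $V+\R x$. Eventually $\dim V\geq s$, so $u$ is invariant under a subspace $V_0$ of dimension $n-2$. Write $X=V_0\times C''$. The energy of $u$ on $[0,1]^{n-2}\times\{2^{-j-1}<|y|<2^{-j}\}$ does not depend on $j$. The sum over $j\geq0$ is finite, so $du=0$. This contradicts \eqref{spine}.
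\end{proof}

Following Cheeger-Naber \cite{CN}, who proved estimates like \eqref{Lp} on smooth domains, we use the regularity scale
\[
r_u(x)=\sup\{r\leq1:B_r(x)\subset B_4\text{ and }|du|\leq1/r\text{ a.e.\ on }B_r(x)\},\qquad\sup\emptyset=0 .
\]
We have $|du|\leq1/r_u$ almost everywhere and $r_u\leq\dist(\cdot,\sing u)$.

\begin{proof}[Proof of Theorem \ref{reg}]
It remains to bound $\fint_{B_1}r_u^{-p}$. We claim that there is $c>0$ such that, for every minimizing $u$ on $B_4$, there are finitely many balls $B_{r_j}(x_j)$ with $x_j\in B_2$, $c\leq r_j\leq1/2$, and
\begin{equation}\label{cover}
\sum_jr_j^{-p}\,\m(B_{r_j}(x_j))\leq\tfrac14\m(B_1),\qquad r_u\geq c\ \text{ on }B_1\setminus\bigcup_jB_{r_j}(x_j).
\end{equation}
We claim this for $p=2$ on all spaces. We also claim it for each $p\in(2,3)$ on non-collapsed spaces with $\Ha^n(B_1)\geq v$, where $c$ may depend on $p$ and $v$.

Suppose the claim fails for maps $u_i$ with $c=1/i$. Normalize the measures and pass to a limit $u$ by Theorem \ref{comp}. Let $E=\sing u\cap\{d(o,\cdot)\leq1\}$. For $x\in E$ and $r\leq1$ we have $\theta_u(x,r)>\epsilon$. So $\m(E)=0$ by Lebesgue's differentiation theorem. For a maximal $r$-separated set $\{x_j\}\subset E$,
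\begin{equation}\label{null}
\sum_jr^{-2}\m(B_r(x_j))\leq C\int_{\{\dist(\cdot,E)<r\}}|du|^2\longrightarrow0\qquad(r\to0).
\end{equation}
In the non-collapsed case, Proposition \ref{dim} shows that $E$ is empty if $n=2$, and that $\Ha^{n-p}(E)=0$ otherwise. In each case $E$ is covered by finitely many small open balls, centered on $E$, which satisfy the first inequality of \eqref{cover} strictly. Transfer these balls to $X_i$. The rest of the closed unit ball of $X$ is compact and disjoint from $\sing u$. By Theorem \ref{comp}, $r_{u_i}$ is bounded below on the rest of $B_1(o_i)$ for large $i$. This is a contradiction.

Since $r_j\geq c$, the claim for $p=2$ implies the claim for some $p(n,N)>2$, with $1/2$ in place of $1/4$. Now apply the claim to each rescaled ball $B_{4r_j}(x_j)\subset B_4$, and repeat. In the non-collapsed case, the Bishop-Gromov inequality gives one value of $v$ for all these balls. The balls $B_r(x)$ of generation $k$ satisfy
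\[
\sum r^{-p}\m(B_r(x))\leq2^{-k}\m(B_1).
\]
On each of them, $r_u\geq cr$ outside the balls of the next generation. The points that are covered in every generation form a null set. Hence $\int_{B_1}r_u^{-p}\leq2c^{-p}\m(B_1)$, which gives \eqref{Lp}.
\end{proof}

\section{Targets which are not Simply Connected}

If $\pi_1(N)\neq0$, Lemma \ref{HL} is not available. We will show instead that $u$ can be cut by passing through a two-dimensional complex. The result is the following.

\begin{prop}\label{eps2}
Let $u:B_1\to N$ be minimizing, and suppose that we are in one of these cases.

\smallskip
\noindent\textbf{Case I.} $X$ satisfies the hypotheses of Theorem \ref{chart}.

\noindent\textbf{Case II.} $X$ is a complete Riemannian $n$-manifold with $\Ric\geq-1$, and the Dehn function of $\pi_1(N)$ is at most quadratic.

\smallskip
\noindent If $\theta_u(o,1)\leq\epsilon(n,N)$, then $|du|^2\leq C\theta_u(o,1)$ on $B_{1/2}$.
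\end{prop}

\subsection{Cellular models}
We first convert area into energy, using the collar argument of Lytchak-Wenger-Young \cite{LWY}. We identify the standard triangle with the unit disc $D$ by a fixed bi-Lipschitz map.

\begin{lemma}\label{fill}
Let $\gamma:\partial D\to N$ be $L$-Lipschitz, with a Lipschitz extension $f:D\to N$ of area $\mathcal A$. Then $\gamma$ has a Lipschitz extension $F:D\to N$ with $\int_D|DF|^2+(\diam F(D))^2\leq C(\mathcal A+L^2)$.
\end{lemma}

\begin{proof}
If $L$ is small, project the cone over $\gamma$ to $N$. Otherwise the diameter bound is trivial. We may assume that $f(x)=\gamma(x/|x|)$ for $|x|\geq1/2$. Give $D$ the metric $f^*g_N+\eta|dx|^2$ on $\{|x|<1/2\}$ and $|dx|^2$ elsewhere. For small $\eta>0$, the energy of $f$ in this metric is at most $2\mathcal A+CL^2$. The measurable Riemann mapping theorem gives a quasiconformal homeomorphism $\Psi$ of $D$ which takes this conformal structure to the standard one and fixes $0$. Then $f\circ\Psi^{-1}$ has the same energy in the standard metric.

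By reflection, $\Psi$ extends to a univalent holomorphic function on $\{1/2<|x|<2\}$. By Koebe's distortion theorem, the values of $|\Psi'|$ on $\partial D$ are uniformly comparable, and their mean is $1$. So $\hat\Psi(x)=|x|\Psi(x/|x|)$ is uniformly bi-Lipschitz. The map $f\circ\Psi^{-1}\circ\hat\Psi$ extends $\gamma$ and satisfies the energy bound. It is continuous, and Lipschitz near $\partial D$. Mollify it in the interior and project to $N$.
\end{proof}

Let $A$ be the shell in Definition \ref{cut}. A \emph{mesh} is a $10^{-3}$-Lipschitz function $\rho\geq0$ on $X$ with $\{\rho>0\}=A$. Choose a maximal family of points $x_a\in A$ such that the balls $B_{\rho_a/4}(x_a)$ are disjoint, where $\rho_a=\rho(x_a)$. Then the balls $\mathsf B_a=B_{\rho_a}(x_a)$ cover $A$. The balls $100\mathsf B_a$ lie in $A$, are locally finite there, and have bounded overlap. Two of them that meet have comparable radii.

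From now on $\rho=10^{-3}\min\{d(o,\cdot)-s,\ s+\ell-d(o,\cdot)\}_+$ and $\theta_a=\theta_u(x_a,100\rho_a)$. Write $a\sim b$ if $d(x_a,x_b)\leq2\rho_a+2\rho_b$. Let $\mathcal K$ be the complex whose simplices are the sets of at most three pairwise related indices, each realized as a standard simplex. It has bounded degree.

A \emph{cellular model} of $u$ is a continuous map $F:\mathcal K\to N$, Lipschitz on each simplex and of constant speed on each edge, such that
\begin{equation}\label{model}
\fint_{\mathsf B_a}|u-F(a)|^2\leq C\theta_a,\qquad e(\sigma):=\int_\sigma|DF|^2+(\diam F(\sigma))^2\leq C\sum_{a\in\sigma}\theta_a
\end{equation}
for all vertices $a$ and all edges and triangles $\sigma$.

\begin{lemma}\label{modelcut}
If $u$ has a cellular model on every shell, then $u$ can be cut in $B_1$.
\end{lemma}

\begin{proof}
Let $w$ and $\Lambda$ be as in Definition \ref{cut}. Let $v=\chi w+(1-\chi)u$, where $\chi$ decreases linearly from $1$ to $0$ as $d(o,\cdot)$ goes from $s+\ell/3$ to $s+2\ell/3$. Put
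\[
E_a=\rho_a^2\fint_{100\mathsf B_a}|du|^2+\Lambda^2+\ell^{-2}|u-w|^2 .
\]
Then $\sum_a\rho_a^{-2}\m(\mathsf B_a)E_a$ is bounded by the right side of \eqref{cuteq}.

Call $a$ \emph{inner} if $d(o,x_a)<s+\ell/2$. At inner vertices redefine $F(a)=w(x_a)$. Redefine $F$ by a shortest geodesic on each edge with an inner vertex. If all vertices of a simplex $\sigma$ are inner, its edges have length at most $C\rho_a\Lambda$, for $a\in\sigma$. If only some are inner, then $\rho_a$ is comparable to $\ell$ for $a\in\sigma$, and the squared lengths are at most $C\sum_{a\in\sigma}E_a$. In both cases the lengths are small when $c(\ell)$ is small. So we can fill each triangle with an inner vertex by a projected cone. The new map satisfies
\begin{equation}\label{model2}
\fint_{\mathsf B_a}|v-F(a)|^2\leq CE_a,\qquad e(\sigma)\leq C\sum_{a\in\sigma}E_a .
\end{equation}

Next we map $A$ to $\mathcal K$ by a random projection of Federer-Fleming type. Let $I$ be a set of pairwise related indices; its size is bounded. Put $D_I=\{y\in(-1,1)^I:\max_ay_a>1/4\}$. For $y\in D_I$, let $M(y)$ be the fourth largest entry of the list formed by the $y_a$ and four zeros. Define
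\[
S(y)=\sum_{a\in I}(y_a-M(y))_+,\qquad b_a(y)=\frac{(y_a-M(y))_+}{S(y)} .
\]
At most three of the $b_a$ are nonzero, so they are the barycentric coordinates of a point $b(y)\in\mathcal K$. The bounded map $G=F\circ b$ is locally Lipschitz outside $\{S=0\}$, which lies in finitely many subspaces of codimension three. Also $|Db|\leq C/S$.

Divide $D_I$ into regions on which the order of the numbers $y_a$ and $0$ is fixed. If fewer than three $b_a$ are nonzero, then $M=0$ and $S>1/4$. If three are nonzero, then in the coordinates $S$, $b$ and the remaining $y_a$, the volume element has a factor $S^2$, which cancels $S^{-2}$. In both cases Fubini's theorem gives
\[
G\in W^{1,2}(D_I),\qquad\int_{D_I}|DG|^2\leq C\sum_{\sigma\subset I}e(\sigma).
\]

Let $\phi_a=\min\{1,(2-d(\cdot,x_a)/\rho_a)_+\}$. Let $t_a$ be independent and uniformly distributed in $(1/4,1/2)$. Near $x\in A$, define $z=G((\phi_a-t_a)_{a\in I})$, with $I=\{a:d(x,x_a)\leq2\rho_a\}$. Negative entries do not affect $b$, so these definitions agree. By Lemma \ref{avg}, $z\in W^{1,2}_{loc}(A,N)$ almost surely. On $\mathsf B_a$, both $\rho_a^2\,\mathbb E|dz|^2$ and $|z-F(a)|^2$ are at most $C\sum_{b\sim a}E_b$. By \eqref{model2}, for some choice of the $t_a$,
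\[
\int_A|dz|^2+\rho^{-2}|z-v|^2\leq C\sum_a\rho_a^{-2}\m(\mathsf B_a)E_a .
\]
It follows that the maps $\min\{1,(k\rho-1)_+\}(z-v)$, which have compact support in $A$, stay bounded in $W^{1,2}(X)$ as $k\to\infty$. So $z-v$, extended by zero, belongs to $W^{1,2}(X)$. Setting $z=v$ outside $A$ finishes the proof.
\end{proof}

\subsection{Case I: Non-collapsing}
A long loop in $N$ may have enormous filling area, or no filling at all. The triangles of a model must therefore be taken from $u$ itself. We take them flat in the chart $h$. This is useful because flatness is preserved by all the affine maps $T_{x,r}$.

\begin{proof}[Proof of Proposition \ref{eps2} in Case I]
The conclusion of Theorem \ref{chart} passes to sub-balls, and $\m(B_r(x))$ is comparable to $r^n$ for $x\in B_1$ and $r\leq1$. By Proposition \ref{eps} and Lemma \ref{modelcut}, it suffices to construct a cellular model from these two facts.

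\emph{Smoothing.} Choose numbers $0<\tau_a\leq\rho_a/100$, to be fixed below, and consider the finer mesh
\[
\rho'=\min\Big\{\rho,\ \inf_a\big(\tau_a+10^{-3}\dist(\cdot,10\mathsf B_a)\big)\Big\}.
\]
It is positive on $A$ by local finiteness. Denote its balls by $\mathsf B'_j=B_{r_j}(x'_j)$. Put $\theta'_j=\theta_u(x_j',100r_j)$ and $T_j'=T_{x_j',100r_j}$. Fix a smooth function $\psi\geq0$ on $\R^n$, equal to $1$ on $\{|\xi|\leq2\}$ and supported in $\{|\xi|\leq3\}$. Then $\psi_j(y)=\psi(T_j'y/r_j)$ equals $1$ on $h(\mathsf B_j')$. By \eqref{onto} it is supported in $h(4\mathsf B'_j)$. So
\[
V=\sum_j\psi_j\,u_{\mathsf B_j'}\Big/\sum_j\psi_j
\]
is a smooth map on the open set $h(A)$.

If $4\mathsf B'_k$ meets $\mathsf B'_j$, then $T'_k(T'_j)^{-1}$ sends a ball of radius $r_j/2$ into $T_k'h(\mathsf B_j')$, which has diameter at most $Cr_j$. So its linear part is bounded. With \eqref{poinc} this gives, on $h(\mathsf B'_j)$,
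\[
\dist(V,N)\leq C\sqrt{\theta_j'},\qquad r_j\,|D(V\circ(T'_j)^{-1})|\circ T_j'\leq C\sqrt{\theta_j'} .
\]
Let $\triangle\subset h(A)$ be a flat simplex of dimension $k\in\{1,2\}$. The set $T'_j(\triangle\cap h(\mathsf B_j'))$ lies in a $k$-plane and has diameter at most $3r_j$. Hence the $k$-volume of the map $V$ on this piece, counted with multiplicity, satisfies
\begin{equation}\label{piece}
\vol_k\big(V|_{\triangle\cap h(\mathsf B_j')}\big)\leq C(\theta'_j)^{k/2}.
\end{equation}

\emph{Random simplices.} Choose independent points $y_a\in h(\mathsf B_a)$, uniformly distributed with respect to Lebesgue measure. For a simplex $\sigma$ of $\mathcal K$ of dimension $k\in\{0,1,2\}$, let $\triangle_\sigma$ be the affine simplex spanned by the $y_b$ with $b\in\sigma$. Fix $a\in\sigma$ and use the coordinates $T_{x_a,100\rho_a}$. In these coordinates each $y_b$ lies within $6\rho_a$ of the origin. By \eqref{onto} it has density at most $C\rho_a^{-n}$, and $\triangle_\sigma\subset h(7\mathsf B_a)$.

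Let $J_a$ be the set of $j$ such that $\mathsf B_j'$ meets $7\mathsf B_a$. For these $j$ we have $r_j\leq\tau_a$ and $100\mathsf B_j'\subset100\mathsf B_a$. We claim that
\begin{equation}\label{prob}
\mathbb P\big(\triangle_\sigma\cap h(\mathsf B_j')\neq\emptyset\big)\leq C(r_j/\rho_a)^{n-k}.
\end{equation}
Indeed, by the Lipschitz bound in Theorem \ref{chart}, $h(\mathsf B_j')$ has diameter at most $Cr_j$ in our coordinates. Take an $(r_j/\rho_a)$-net in the standard $k$-simplex with at most $C(\rho_a/r_j)^k$ points $\lambda$. If the intersection is nonempty, one of the points $\sum\lambda_by_b$ lies in a fixed ball of radius $Cr_j$. Each such point has density at most $C\rho_a^{-n}$, since some $\lambda_b\geq1/3$. This proves \eqref{prob}.

By bounded overlap,
\[
\sum_{j\in J_a}(r_j/\rho_a)^n\leq C,\qquad\sum_{j\in J_a}(r_j/\rho_a)^{n-2}\theta_j'\leq C\theta_a .
\]
Combine these with \eqref{piece} and \eqref{prob}, using the Cauchy-Schwarz inequality when $k=1$. We get
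\begin{equation}\label{E1}
\mathbb E\,\vol_k(V|_{\triangle_\sigma})\leq C\theta_a^{k/2},\qquad k=1,2 .
\end{equation}
The case $k=0$ of \eqref{prob} gives
\begin{equation}\label{E2}
\mathbb E\,|V(y_a)-u_{\mathsf B_a}|\leq C\sum_{j\in J_a}(r_j/\rho_a)^n\fint_{100\mathsf B_j'}|u-u_{\mathsf B_a}|\leq C\sqrt{\theta_a}.
\end{equation}

Call $j$ \emph{bad} if $\theta_j'>\kappa$. Here $\kappa=\kappa(n,N)>0$ is chosen so that $\pi\circ V$ is smooth on $h(\mathsf B_j')$ for all other $j$. Let $U_a$ be the union of the balls $100\mathsf B_j'$ over the bad $j\in J_a$. Then
\[
\sum_{j\in J_a\text{ bad}}r_j^{n-2}\leq C\int_{U_a}|du|^2,\qquad\m(U_a)\leq C\tau_a^2\int_{B_1}|du|^2 .
\]
By absolute continuity of the integral, the first sum tends to zero as $\tau_a\to0$, uniformly in the other choices. By \eqref{prob}, for any $\eta>0$ we can fix the $\tau_a$ so that every $\sigma$ satisfies
\begin{equation}\label{E3}
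\mathbb P\big(\triangle_\sigma\text{ meets }h(\mathsf B_j')\text{ for some bad }j\big)\leq\eta .
\end{equation}

\emph{Selection.} The estimates \eqref{E1}--\eqref{E3} bound the expectations of countably many nonnegative random variables. Each variable depends on at most three of the $y_a$, and each $y_a$ enters at most $m=m(n)$ variables. Fix the $y_a$ one at a time. By Markov's inequality, we can do this so that each affected conditional expectation grows by a factor of at most $2m$. In the end every variable is at most $(2m)^3$ times its expectation. If $\eta<(2m)^{-3}$, no simplex meets $h(\mathsf B'_j)$ for a bad $j$.

Put $F(a)=\pi(V(y_a))$. The first inequality of \eqref{model} follows from \eqref{E2} and \eqref{poinc}. On an edge $\sigma$, let $F$ be the constant speed parametrization of $\pi\circ V|_{\triangle_\sigma}$. For a triangle $\sigma$, the loop $F|_{\partial\sigma}$ is $C\sqrt{\theta_a}$-Lipschitz. It bounds the disc $\pi\circ V|_{\triangle_\sigma}$, joined to an annulus of zero area which changes the parametrization. This Lipschitz disc has area at most $C\theta_a$. Lemma \ref{fill} completes the model.
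\end{proof}

Every point with $\Theta>1-\delta$ has a neighborhood in which all sufficiently small balls, after rescaling, are in Case I. The argument of \eqref{null} therefore gives the following.

\begin{cor}
Let $u$ be a minimizing map from an open subset of a non-collapsed $\RCD(K,n)$ space into any closed manifold. Then $\Ha^{n-2}(\sing u\cap\{\Theta>1-\delta(n)\})=0$.
\end{cor}

\subsection{Case II: Collapsing}
Let $\tilde N$ be the universal cover of $N$. By the filling theorem \cite{Br}, our hypothesis means that every Lipschitz loop of length $L$ in $\tilde N$ bounds a Lipschitz disc of area at most $CL^2$.

\begin{proof}[Proof of Proposition \ref{eps2} in Case II]
Put $\theta=\theta_u(o,1)$. We first show that $u$ lifts to $\tilde N$ on $B_{1/32}$, although this ball need not be simply connected. On each coordinate ball, $u$ has a $W^{1,2}$ lift, unique up to a deck transformation \cite{BC}. The germs of lifts form a principal $\pi_1(N)$-covering of $B_1$, which carries an equivariant lift $\tilde u$. Fix a point $\tilde o$ over $o$.

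We compare averages as in the covering lemma of Kapovitch-Wilking \cite{KW}. Let $k$ be the number of $g\in\pi_1(N)$ with $d(g\tilde o,\tilde o)<1/2$. Each point of $B_{1/4}$ has at most $k$ preimages in $B_{1/4}(\tilde o)$ and at least $k$ in $B_{3/4}(\tilde o)$. Volume comparison on the covering gives $\fint_{B_{1/4}(\tilde o)}|d\tilde u|^2\leq C\theta$. The segment inequality \cite{CC0} implies
\begin{equation}\label{seg}
\fint_{B_r(x)}\fint_{B_r(x)}d(\tilde u(y),\tilde u(z))^2\,dy\,dz\leq Cr^2\fint_{B_{2r}(x)}|d\tilde u|^2 .
\end{equation}
So there is $\xi\in\tilde N$ with $\fint_{B_{1/8}(\tilde o)}d(\tilde u,\xi)^2\leq C\theta$. Suppose $d(g\tilde o,\tilde o)<1/16$. Then $B_{1/16}(\tilde o)$ and its translate by $g$ both lie in $B_{1/8}(\tilde o)$, so $d(\xi,g\xi)^2\leq C\theta$. For small $\theta$ this forces $g=1$. Thus $B_{1/32}(\tilde o)$ projects bijectively onto $B_{1/32}$, and $u$ lifts there.

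On a shell in any sub-ball of $B_{1/32}$, use \eqref{seg} to choose $\xi_a\in\tilde N$ with $\fint_{10\mathsf B_a}d(\tilde u,\xi_a)^2\leq C\theta_a$. If $a\sim b$, then $d(\xi_a,\xi_b)^2\leq C(\theta_a+\theta_b)$. Join these points by shortest geodesics and fill the triangles by the quadratic inequality. After projecting to $N$, Lemma \ref{fill} gives a cellular model. By Lemma \ref{modelcut} and Proposition \ref{eps}, $|du|^2\leq C\theta$ on $B_{1/64}$. Apply this conclusion to the balls $B_{1/2}(x)$ with $x\in B_{1/2}$.
\end{proof}

\subsection{Passing to the limit}
The last step is the concentration argument of Schoen \cite{Sc}.

\begin{proof}[Proof of Theorem \ref{gen}]
Pass to a subsequence with $u_i\to u$ in $L^2_{loc}$ and $|du_i|^2\m_i\rightharpoonup\mu$. Let $U\subset B_1$ be the open set of points near which the $u_i$ are eventually uniformly Lipschitz, and put $\Sigma=B_1\setminus U$. Locally in $U$, the convergence is uniform and $\Delta u_i$ is bounded. By Theorem \ref{stab}.ii and polarization, equation \eqref{EL} passes to the limit on $U$.

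Let $S=\{\Theta\leq1-\delta\}$ in Case I and $S=\emptyset$ in Case II. By \S\ref{nc}, $S$ has $\sigma$-finite codimension two measure. Let $x\in\Sigma\setminus S$ and $x_i\to x$. For each small $r$, Proposition \ref{eps2} applies to the rescaled balls $B_r(x_i)$ when $i$ is large. In Case I this follows from volume convergence. Hence
\[
\mu(\{d(x,\cdot)\leq r\})\geq\epsilon\,r^{-2}\m(B_r(x))\quad\text{for all small }r .
\]
By the Vitali covering lemma, $\Sigma\setminus S$ has finite codimension two measure.

A set of finite codimension two measure has zero capacity. Indeed, cover it by small balls and take the supremum of their cut-off functions. As the radii shrink, these functions have bounded energy and tend to zero in $L^2$, so convex combinations of them tend to zero in $W^{1,2}$. By countable subadditivity, $\Sigma$ has zero capacity. So there are functions $0\leq\phi_k\leq1$, equal to $1$ near $\Sigma$, which tend to zero in $W^{1,2}$ and almost everywhere. Testing \eqref{EL} with $(1-\phi_k)\eta$ and letting $k\to\infty$ shows that $u$ is weakly harmonic on $B_1$.
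\end{proof}

\section{Appendix: Harmonic maps which are not minimizing}

We prove Theorem \ref{ex}. The domains will collapse to an interval. A small bubble at each end pulls on the map with a force that survives in the limit. The notation of this section is independent of the preceding ones.

\subsection*{The equations}
On $(\R\times S^1)\times S^2$ and $\R\times S^2$, consider
\begin{gather*}
g=f(t)^2(dt^2+d\vartheta^2)+\lambda^2W(t)g_{S^2},\qquad h=d\beta^2+\psi(\beta)^2g_{S^2},\\
u=\big(\beta(t),(\sin\alpha(t)\,e^{i\vartheta},\cos\alpha(t))\big).
\end{gather*}
Put $P=W\psi(\beta)^2$, $p=P'/P$ and $E=\alpha'^2+\sin^2\alpha$. The map $u$ is harmonic if and only if
\begin{equation}\label{ode}
\alpha''+p\alpha'=\sin\alpha\cos\alpha,\qquad(W\beta')'=P\,\frac{\psi_\beta}{\psi}\,E .
\end{equation}
We will choose $\alpha$, define $P$ by the first equation, and solve the second for $\beta$ with $W=P\psi(\beta)^{-2}$.

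Put $c=f'/f$ and $b=W'/W$. The Ricci tensor is diagonal, with
\begin{equation}\label{ric}
\Ric(\partial_t,\partial_t)=-c'-b'-\tfrac12b^2+cb,\qquad\Ric(\partial_\vartheta,\partial_\vartheta)=-c'-cb .
\end{equation}
On the factor $S^2$ it equals $(1-\lambda^2W''/2f^2)g_{S^2}$.

We fix a large number $T\geq4$ and then a small number $a>0$, as specified below. Put $\beta_*=2/a$. Choose $\psi>0$ smooth, symmetric about $\beta_*$, constant outside a compact set, and equal to $e^{a\beta}$ on $[-1,1/a]$. Closing off the band $[-1,2\beta_*+1]\times S^2$ gives a fixed metric $h$ on $S^3$. The sequence is indexed by $R\geq T$, with $R\to\infty$.

\subsection*{The region $t\leq2R$}
In this step $C$ denotes an absolute constant. Let $f^2=e^{2t}/(1+e^{2t})$, so that $c=1/(1+e^{2t})$ and $-c'=2cf^2$. Let $s$ be smooth, concave and nondecreasing, equal to $t+T$ on $[0,R]$ and constant near $2R$. Put $\sigma=s'/s\in[0,1/T]$. Solve
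\[
\zeta'=\zeta(2+\zeta)-2\sigma(1+\zeta),\qquad\zeta(2R)=0,
\]
backwards on $[0,2R]$. The right side is nonpositive at $\zeta=0$ and positive at $\zeta=2/T$. Hence $0\leq\zeta\leq2/T$ and $|\zeta'|\leq C/T$. On $[0,1]$ we also have $|\zeta''|\leq C/T$.

Fix a smooth nondecreasing function $\chi$, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. Define $\xi=t$ for $t\leq0$ and $\xi'=1+\chi\zeta$ for $t\geq0$. Put $\alpha=2\arctan e^\xi$. The first equation of \eqref{ode} holds with
\[
p=\frac{(\xi'^2-1)\tanh\xi-\xi''}{\xi'} .
\]
For $t\leq0$ we have $p=0$, and we take $P=1$. For $t\geq1$, the equation for $\zeta$ gives
\[
p=2\sigma-(1-\tanh\xi)\,\frac{\zeta(2+\zeta)}{1+\zeta} .
\]
Thus $p-2\sigma$ and its derivative are bounded by $CT^{-1}e^{-2t}$ on $[0,2R]$. So $P$ is comparable to $(s/T)^2$ there. Since $\sigma'+\sigma^2=s''/s\leq0$, we obtain on $(-\infty,2R]$
\begin{equation}\label{pbound}
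|p|\leq Cf^2/T,\qquad p'+\tfrac12p^2\leq Ccf^2/T .
\end{equation}

Let $Q(t)=\int_{-\infty}^tPE$. Then $Q=4f^2$ for $t\leq0$, and $2\leq Q\leq C$ on $[0,2R]$. Define $\beta$ by
\[
e^{-2a\beta}=y:=1-2a^2\int_{-\infty}^tQ/P .
\]
The integral is at most $CT$. For small $a$ we therefore have $1/2\leq y\leq1$ and $0\leq\beta<1/a$. Then $W=Py$ and $W\beta'=aQ$, so the second equation of \eqref{ode} holds. For $t\leq0$, the map to $S^2$ is inverse stereographic projection in the coordinate $e^{t+i\vartheta}$, and $y=1-4a^2\log(1+e^{2t})$. Hence $g$ and $u$ extend smoothly over $t=-\infty$.

Write $b=p-k$, where $0\leq k=2a^2Q/W\leq Ca^2f^2$. Since $k'=2a^2E/y-kb$,
\[
b'+\tfrac12b^2=p'+\tfrac12p^2-\tfrac12k^2-2a^2E/y\leq p'+\tfrac12p^2 .
\]
By \eqref{pbound}, both expressions in \eqref{ric} are at least $cf^2(2-C/T-Ca^2)$. We fix $T$ and $a$ so that this is nonnegative.

\subsection*{Closing the manifold}
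From now on constants may depend on $T$, $a$ and $\psi$, but not on $R$. For $t\geq2R$ put
\[
f^2=1-\frac{1-\chi(t-2R)}{1+e^{2t}},\qquad\alpha'=\big(\sin^2\alpha+\kappa^2\chi(t-2R)\big)^{1/2},
\]
where $0<\kappa\leq e^{-4R}$. This continues $f$ and $\alpha$ smoothly. Let $L$ be the time at which $\alpha=\pi$. It depends continuously on $\kappa$, is $O(R)$ for $\kappa=e^{-4R}$, and tends to infinity as $\kappa\to0$.

The first equation of \eqref{ode} now holds with $p=-\kappa^2\chi'(t-2R)/2\alpha'^2$. Since $e^{-3R}\leq\sin\alpha(2R)\leq2e^{-2R}$, the functions $p,p',c,c'$ are $O(e^{-2R})$ on $[2R,L]$. They vanish for $t\geq2R+1$. In particular $P$ is comparable to $R^2$ on $[2R,L]$. Moreover $E$ and $\int_{2R}^LE$ are $O(e^{-4R})$ there.

Continue $\beta$ by the second equation of \eqref{ode}. On $[2R,L]$ we get
\[
W\beta'=aQ(2R)+O(R^2e^{-4R}),
\]
so $\beta'$ is positive and comparable to $R^{-2}$. By the intermediate value theorem we can choose $\kappa$ with $\beta(L)=\beta_*$. Then $L$ is comparable to $R^2$. From $b=p-2\beta'\psi_\beta/\psi$ and $\beta''=-b\beta'+\psi\psi_\beta E$ we get $b=O(R^{-2})$ and $b'=O(R^{-4})$. So both expressions in \eqref{ric} are $O(R^{-4})$ on $[2R,L]$.

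Extend $f$ and $W$ evenly about $t=L$, and extend $\alpha-\pi$ and $\beta-\beta_*$ oddly. The extension is smooth by uniqueness for \eqref{ode}, because $P$ is constant near $L$. We obtain a smooth metric on $S^2\times S^2$ and a smooth harmonic map $u_R$ into $(S^3,h)$. Choose $\lambda$ so small that $\lambda^2W\leq1$ and $\lambda^2W''\leq2f^2$. Then $g_R=L^{-2}g$ has $\Ric\geq-C$ and bounded diameter. A fixed further rescaling gives $\Ric\geq-1$.

\subsection*{The limit}
The integrals $\int PE\,dt$ and $\int W\beta'^2\,dt\leq2\beta_*\sup W\beta'$ are bounded, while $\int Wf^2\,dt$ is comparable to $L^2$. Hence
\[
\fint|du_R|_{g_R}^2=L^2\,\frac{\int(W\beta'^2+PE)\,dt}{\int Wf^2\,dt}\leq C .
\]
Put $r=t/L$. Along a subsequence, the manifolds converge to $[0,2]$. Locally uniformly on $(0,2)$ we have $\alpha\to\pi$ and $\beta\to\beta_\infty$, where $\psi(\beta_\infty)^{-2}\partial_r\beta_\infty$ is a positive constant. The normalized volumes converge to a multiple $\m$ of $\psi(\beta_\infty)^{-2}dr$. So $u_R$ converges in $L^2$ to $u=(\beta_\infty,\text{south pole})$. For the tangent field $\eta=r\,\partial_\beta$ along $u$, the left side of \eqref{EL} equals $\int\partial_r\beta_\infty\,d\m>0$. Thus $u$ is not weakly harmonic.

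Finally, let $o_R$ be a point over $t=-\infty$. For each fixed $r\leq1$ we have $\limsup_R\theta_{u_R}(o_R,r)\leq Cr$, whereas $|du_R|_{g_R}(o_R)\geq L\to\infty$. This proves the last assertion of Theorem \ref{ex}.\qed

\begin{thebibliography}{HNW}
\bibitem[AH1]{AH1} L. Ambrosio, S. Honda, \emph{New stability results for sequences of metric measure spaces with uniform Ricci bounds from below}, in Measure theory in non-smooth spaces, De Gruyter, 2017.
\bibitem[AH2]{AH2} L. Ambrosio, S. Honda, \emph{Local spectral convergence in $\RCD^*(K,N)$ spaces}, Nonlinear Anal. 177 (2018).
\bibitem[BC]{BC} F. Bethuel, D. Chiron, \emph{Some questions related to the lifting problem in Sobolev spaces}, Contemp. Math. 446 (2007).
\bibitem[Br]{Br} M. Bridson, \emph{The geometry of the word problem}, in Invitations to geometry and topology, Oxford Univ. Press, 2002.
\bibitem[BNS]{BNS} E. Bru\`e, A. Naber, D. Semola, \emph{Boundary regularity and stability for spaces with Ricci bounded below}, Invent. Math. 228 (2022).
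\bibitem[CC1]{CC0} J. Cheeger, T. Colding, \emph{Lower bounds on Ricci curvature and the almost rigidity of warped products}, Ann. of Math. 144 (1996).
\bibitem[CC2]{CC} J. Cheeger, T. Colding, \emph{On the structure of spaces with Ricci curvature bounded below I--III}, J. Differential Geom. 46 (1997) and 54 (2000).
\bibitem[CJN]{CJN} J. Cheeger, W. Jiang, A. Naber, \emph{Rectifiability of singular sets of noncollapsed limit spaces with Ricci curvature bounded below}, Ann. of Math. 193 (2021).
\bibitem[CN]{CN} J. Cheeger, A. Naber, \emph{Quantitative stratification and the regularity of harmonic maps and minimal currents}, Comm. Pure Appl. Math. 66 (2013).
\bibitem[Ch]{Ch} D. R. Cheng, \emph{A compactness result for energy-minimizing harmonic maps with rough domain metric}, arXiv:1506.06122.
\bibitem[DG]{DG} G. De Philippis, N. Gigli, \emph{Non-collapsed spaces with Ricci curvature bounded from below}, J. \'Ec. polytech. Math. 5 (2018).
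\bibitem[GJZ]{GJZ} H. Ge, W. Jiang, H.-C. Zhang, \emph{Partial regularity of harmonic maps from Alexandrov spaces}, arXiv:1907.09646.
\bibitem[Ge]{Ge} L. Gennaioli, \emph{Lipschitz continuity of harmonic maps between $\RCD(K,N)$ spaces and $\mathrm{CAT}(\kappa)$ spaces}, arXiv:2607.27010.
\bibitem[Gi1]{Gi2} N. Gigli, \emph{The splitting theorem in non-smooth context}, arXiv:1302.5555.
\bibitem[Gi2]{Gi} N. Gigli, \emph{On the regularity of harmonic maps from $\RCD(K,N)$ to $\mathrm{CAT}(0)$ spaces and related results}, Ars Inven. Anal. (2023).
\bibitem[GMS]{GMS} N. Gigli, A. Mondino, G. Savar\'e, \emph{Convergence of pointed non-compact metric measure spaces and stability of Ricci curvature bounds and heat flows}, Proc. Lond. Math. Soc. 111 (2015).
\bibitem[HK]{HK} P. Haj\l asz, P. Koskela, \emph{Sobolev met Poincar\'e}, Mem. Amer. Math. Soc. 145 (2000).
\bibitem[HKL]{HKL} R. Hardt, D. Kinderlehrer, F.-H. Lin, \emph{Stable defects of minimizers of constrained variational principles}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 5 (1988).
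\bibitem[HL]{HL} R. Hardt, F.-H. Lin, \emph{Mappings minimizing the $L^p$ norm of the gradient}, Comm. Pure Appl. Math. 40 (1987).
\bibitem[HP]{HP} S. Honda, Y. Peng, \emph{A note on the topological stability theorem from $\RCD$ spaces to Riemannian manifolds}, arXiv:2202.06500.
\bibitem[HS]{HS} S. Honda, Y. Sire, \emph{Sobolev mappings between $\RCD$ spaces and applications to harmonic maps: a heat kernel approach}, arXiv:2105.08578.
\bibitem[HNW]{HNW} E. Hupp, A. Naber, K.-H. Wang, \emph{Lower Ricci curvature and nonexistence of manifold structure}, Geom. Topol. 29 (2025).
\bibitem[JLZ]{JLZ} R. Jiang, H. Li, H.-C. Zhang, \emph{Heat kernel bounds on metric measure spaces and some applications}, Potential Anal. 44 (2016).
\bibitem[KW]{KW} V. Kapovitch, B. Wilking, \emph{Structure of fundamental groups of manifolds with Ricci curvature bounded below}, arXiv:1105.5955.
\bibitem[Ke]{Ke} C. Ketterer, \emph{Cones over metric measure spaces}, J. Math. Pures Appl. 103 (2015).
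\bibitem[KL]{KL} Y. Kitabeppu, S. Lakzian, \emph{Characterization of low dimensional $\RCD^*(K,N)$ spaces}, Anal. Geom. Metr. Spaces 4 (2016).
\bibitem[KS]{KS} K. Kuwae, T. Shioya, \emph{Variational convergence over metric spaces}, Trans. Amer. Math. Soc. 360 (2008).
\bibitem[Li]{Li} F.-H. Lin, \emph{Analysis on singular spaces}, in Collection of papers on geometry, analysis and mathematical physics, World Scientific, 1997.
\bibitem[Lu]{Lu} S. Luckhaus, \emph{Partial H\"older continuity for minima of certain energies among maps into a Riemannian manifold}, Indiana Univ. Math. J. 37 (1988).
\bibitem[LWY]{LWY} A. Lytchak, S. Wenger, R. Young, \emph{Dehn functions and H\"older extensions in asymptotic cones}, J. Reine Angew. Math. 763 (2020).
\bibitem[MN]{MN} A. Mondino, A. Naber, \emph{Structure theory of metric measure spaces with lower Ricci curvature bounds}, J. Eur. Math. Soc. 21 (2019).
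\bibitem[MS]{MS} A. Mondino, D. Semola, \emph{Lipschitz continuity and Bochner-Eells-Sampson inequality for harmonic maps from $\RCD(K,N)$ spaces to $\mathrm{CAT}(0)$ spaces}, arXiv:2202.01590.
\bibitem[O]{OAI} OpenAI, \emph{Bi-Lipschitz coordinates at regular points of noncollapsed $\RCD$ spaces}, preprint, September 2026, github.com/openai/math.
\bibitem[Ra]{Ra} T. Rajala, \emph{Local Poincar\'e inequalities from stable curvature conditions on metric spaces}, Calc. Var. Partial Differential Equations 44 (2012).
\bibitem[Sc]{Sc} R. Schoen, \emph{Analytic aspects of the harmonic map problem}, in Seminar on nonlinear partial differential equations, Springer, 1984.
\bibitem[SU]{SU} R. Schoen, K. Uhlenbeck, \emph{A regularity theory for harmonic maps}, J. Differential Geom. 17 (1982).
\bibitem[Sh]{Shi} Y. Shi, \emph{A partial regularity result of harmonic maps from manifolds with bounded measurable Riemannian metrics}, Comm. Anal. Geom. 4 (1996).
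\bibitem[Si]{Si} Z. Sinaei, \emph{Convergence of harmonic maps}, arXiv:1209.5893.
\end{thebibliography}
\end{document}
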